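\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill\rule{3mm}{3mm}\par\medskip}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the Poljak-R\"odl function for graphs of given order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Poljak-R\"odl function $f(n)$ is the least chromatic number of a product $G\times H$ of two graphs of chromatic number at least $n$. After Shitov refuted Hedetniemi's conjecture that $f(n)=n$, Zhu proved that $f(n)\le(\frac12+o(1))n$. A recent topological argument of Raanes shows that $f$ is bounded, but does not estimate the order of the factors. Let $f(n,N)$ be the same minimum over factors with at most $N$ vertices. We prove that, for an absolute constant $\delta>0$,
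$$f(n,N)=\Theta\left(\frac{n}{\log(2N/n)}\right)\qquad\text{for all } n\le N\le n2^{n^{\delta}}.$$
Thus Zhu's constant $\frac12$ can be replaced by any $\epsilon>0$ using factors of linear order $2^{O(1/\epsilon)}n$, and this dependence on $\epsilon$ is best possible. It also follows that the largest value of $\min\{\chi(G),\chi(H)\}/\chi(G\times H)$ over $N$-vertex graphs is $\Theta(\log N)$.
\end{abstract}

\section{Introduction}

All graphs in this note are finite and simple. In the \emph{product} $G\times H$, the vertices are the pairs in $V(G)\times V(H)$, and two pairs are adjacent when they are adjacent in both coordinates. We write $[c]=\{1,\ldots,c\}$, and $\log$ has base $2$.

Both projections of the product preserve edges, so $\chi(G\times H)\le\min\{\chi(G),\chi(H)\}$. Hedetniemi \cite{Hedetniemi} conjectured that equality always holds. El-Zahar and Sauer \cite{ES} proved this when the right-hand side is at most $4$, and Zhu \cite{Zhu-frac} proved the corresponding equality for the fractional chromatic number. The conjecture itself was refuted by Shitov \cite{Shitov}. Smaller counterexamples were found in \cite{Zhu-small,Wrochna,Tardif5}.

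The extent of the failure is measured by the Poljak-R\"odl function \cite{PR},
$$f(n)=\min\{\chi(G\times H):\chi(G),\chi(H)\ge n\}.$$
Tardif and Zhu \cite{TZ} showed that $n-f(n)\to\infty$. He and Wigderson \cite{HW} bounded $f(n)/n$ away from $1$ for large $n$. Zhu \cite{Zhu} proved that $f(n)\le(\frac12+o(1))n$, and Tardif \cite{Tardif5} sharpened this to $f(n)\le\lceil n/2\rceil+3$. Recently Raanes \cite{Raanes} used equivariant topology to show that $f$ is bounded. (His preprint states the bound $4$. Zeiss \cite[Section 3.1]{Zeiss} reports a gap, and a correction that gives the bound $5$. Neither bound is used here.)

The graphs of Raanes come from a compactness argument, with no estimate of their order. We ask how badly the conjecture can fail for graphs of a given order. For $N\ge n$, let
$$f(n,N)=\min\{\chi(G\times H):\chi(G),\chi(H)\ge n,\ |V(G)|,|V(H)|\le N\}.$$
An $N$-vertex graph has chromatic number at most $1+\ln N$ times its fractional chromatic number. So by \cite{Zhu-frac}, the ratio $\min\{\chi(G),\chi(H)\}/\chi(G\times H)$ is at most $1+\ln N$ for $N$-vertex factors.

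In this note we show that this bound is attained up to a constant factor. The main result, Theorem \ref{thm-main}, gives an absolute constant $C$ such that for all integers $L\ge2$ and $c\ge L^C$ there are graphs $G,H$ with
$$\chi(G\times H)\le c,\qquad \chi(G),\chi(H)>Lc,\qquad |V(G)|,|V(H)|\le 2^{CL}c.$$
So the ratio $2-o(1)$ of \cite{Zhu} can be replaced by any $L$, with both factors of order linear in $c$. Together with a simple lower bound, this gives
$$f(n,N)=\Theta\left(\frac{n}{\log(2N/n)}\right)\qquad\text{for all } n\le N\le n2^{n^{\delta}},$$
where $\delta>0$ and the implied constants are absolute. We know of no earlier construction in which the ratio is unbounded while the order is polynomial in $n$. We do not determine the order of magnitude of $f(n,N)$ for all larger $N$; see Question \ref{question}.

\section{Test systems}

The usual way to colour a product goes back to \cite{ES}. The vertices of $H$ are maps from $V(G)$ to a set of colours, and a pair is coloured by evaluating the map at the vertex. In our construction the two factors play the same role. Every vertex of either factor carries a partial map on the other factor, and for each pair at least one of the two evaluations is defined. The following notion, modelled on probabilistically checkable proofs, describes the domains of these maps.

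Fix a finite set of \emph{variables} and a finite alphabet. An \emph{assignment} is a map from the variables to the alphabet. A \emph{test} $v$ has a set $D_v$ of variables and a set $\Acc(v)$ of maps from $D_v$ to the alphabet, called its \emph{accepted answers}. An assignment $z$ \emph{passes} $v$ if $z|_{D_v}\in\Acc(v)$.

\begin{definition}
A \emph{$(k,m)$-system} is a finite indexed family $\mathcal T$ of tests, each with at most $m$ accepted answers, together with an assignment $z^u$ for each $u\in\mathcal T$, such that the following hold.
\begin{itemize}
\item[{\rm(T1)}] For all $u,v\in\mathcal T$, possibly equal, $z^u$ passes $v$ or $z^v$ passes $u$.
\item[{\rm(T2)}] For every probability distribution on the set of all assignments, there is a test $v\in\mathcal T$ such that $\Pr[z|_{D_v}=\alpha]<1/k$ for every $\alpha\in\Acc(v)$.
\end{itemize}
\end{definition}

By (T1), each $\Acc(v)$ is non-empty. Our systems are based on Paley tournaments. We count $0$ as a square. The next lemma is the argument of Graham and Spencer \cite{GS}.

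\begin{lemma}\label{lem-paley}
Let $Q$ be an odd prime power and let $X\subseteq\F_Q$ satisfy $Q\ge64^{|X|}$. Then there is $y\in\F_Q$ such that $x-y$ is a non-square for every $x\in X$.
\end{lemma}
\begin{proof}
We may assume $j=|X|\ge1$. Let $\eta$ be the quadratic character, with $\eta(0)=0$. Weil's bound \cite[Theorem 5.41]{LN} gives
$|\sum_y\prod_{x\in X'}\eta(x-y)|\le(|X'|-1)\sqrt Q$ for each non-empty $X'\subseteq X$. Hence
$$\sum_{y\in\F_Q}\ \prod_{x\in X}(1-\eta(x-y))\ge Q-j2^j\sqrt Q\ge Q/2.$$
The terms with $y\in X$ contribute at most $j2^j<Q/2$. So some $y\notin X$ gives a non-zero term, and this $y$ is as required.
\end{proof}

Here is a first example. Let $Q$ be the least odd power of $3$ with $Q\ge64^k$. There is one variable, with values in $\F_Q$. For each $y\in\F_Q$ there is a test which accepts $x$ if and only if $x-y$ is a square, and $z^y$ gives the variable the value $y$. As $Q\equiv3\pmod 4$, one of $x-y$ and $y-x$ is a square, so (T1) holds. Under any distribution, at most $k$ values have probability at least $1/k$, so (T2) follows from Lemma \ref{lem-paley}.

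In this example, both $|\mathcal T|$ and $m$ are $2^{O(k)}$. That is already enough for a ratio of order $\log N$. In Section \ref{sec-few} we reduce $m$ to a polynomial in $k$, which extends the result to $N\le n2^{n^\delta}$.

\section{From tests to graphs}

The purpose of this section is to prove the following theorem.

\begin{theorem}\label{thm-reduction}
There is an absolute constant $L_0\ge 200$ with the following property. Assume $L\ge L_0$ and $c\ge(Lm)^{52}$ are integers and $\mathcal T$ is a $(72L,m)$-system. Then there are graphs $G,H$, each with at most $|\mathcal T|(Lm)^{61}2^{12L}c$ vertices, such that $\chi(G\times H)\le2c$ and $\chi(G),\chi(H)>Lc$.
\end{theorem}

We shall decode each colour class of a factor into at most three assignments. Reading an independent set as an assignment is an idea from \cite{FGLSS,FK}. Throughout the section, let
$$M=(Lm)^9,\qquad \ell=Mm\le(Lm)^{10}.$$
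Note that $c\ge10L\ell^5$. We need two random objects. The first is a pair of graphs, neither of which has a large part resembling the other.

\begin{lemma}\label{lem-outer}
If $L_0$ is large enough, then there are $K_4$-free graphs $A,B$ on the vertex set $[M]$ for which the following statements hold, and also hold with $A$ and $B$ interchanged.
\begin{itemize}
\item[{\rm(a)}] If $S,S'\subseteq[M]$ both have size at least $M/(24L)$, then $B$ has an edge $bb'$ with $b\in S$ and $b'\in S'$.
\item[{\rm(b)}] Let $S\subseteq[M]$ have size at least $M/(4L)$, and let $\phi:S\to[M]\times[m]$. Assume that for each edge $bb'$ of $B[S]$, either $\phi(b)=\phi(b')$, or the first coordinates of $\phi(b)$ and $\phi(b')$ are adjacent in $A$. Then $\phi$ is constant on a set of size at least $|S|/6$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $A,B$ be independent random graphs with edge probability $M^{-3/4}$. Each contains $K_4$ with probability at most $M^{-1/2}$. Condition on a $K_4$-free choice of $A$.

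A pair $S,S'$ violates (a) only if $B$ misses a prescribed set of at least $|S|(|S'|-1)/2\ge M^2/(2304L^2)$ edges.

For (b), fix $S$ and a map $\phi$ all of whose fibres have size less than $|S|/6$. Fewer than $|S|^2/6$ ordered pairs $(b,b')\in S^2$ have $\phi(b)=\phi(b')$. The pairs whose images have adjacent first coordinates form a $K_4$-free graph on $S$. By Tur\'an's theorem, there are at most $2|S|^2/3$ such ordered pairs. So $\phi$ satisfies the hypothesis of (b) only if $B$ misses a prescribed set of at least $|S|^2/12\ge M^2/(2304L^2)$ edges.

Thus (a) or (b) fails with probability at most
$$\left(4^M+(Mm+1)^M\right)\exp\left(-\frac{M^{5/4}}{2304L^2}\right).$$
As $M^{1/4}/L^2\ge(Lm)^{1/4}$ and $\ln(Mm+1)\le11\ln(Lm)$, this tends to $0$ as $L\to\infty$, uniformly in $m$. The same estimate applies with $A$ and $B$ interchanged.
\end{proof}

The second object is a small substitute for the set of all maps from a set $\Lambda$ to $[c]$. Its size is linear in $c$.

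\begin{lemma}\label{lem-family}
Let $1\le|\Lambda|\le\ell$ and $T=Lc\ell^3$. There is a family $\mathcal F$ of at most $200L\ell^52^{12L}c$ injective maps $\Lambda\to[c]$ with the following property. Let $R$ be a graph on $[c]$ with at most $T$ edges, and let $P_\lambda\subseteq[c]$ $(\lambda\in\Lambda)$ be sets with
$$|P_\lambda|\ge c/2\ \text{ for all }\lambda,\qquad\sum_{\lambda\in\Lambda}(c-|P_\lambda|)\le3Lc.$$
Then there is $\rho\in\mathcal F$ such that $\rho(\lambda)\in P_\lambda$ for all $\lambda$, and the image $\im(\rho)$ is independent in $R$.
\end{lemma}
\begin{proof}
Say that a map is \emph{good} for $(P,R)$ if it is injective and satisfies the two conclusions. Let $\gamma=2^{-6L}$. Since $1-\theta\ge4^{-\theta}$ for $0\le\theta\le\frac12$, a uniformly random map $\rho:\Lambda\to[c]$ lies in $\prod_\lambda P_\lambda$ with probability at least $4^{-3L}=\gamma$. Given this event, the values of $\rho$ are independent, and each equals any fixed element with probability at most $2/c$. So the conditional probability that two of them are equal or adjacent in $R$ is at most
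$$\frac{\ell^2}{2}\left(\frac2c+\frac{8T}{c^2}\right)\le\frac{5L\ell^5}{c}\le\frac12.$$
Hence $\rho$ is good for a fixed pair $(P,R)$ with probability at least $\gamma/2$.

Let $r=200\ell^2/\gamma^2$. Take independent uniformly random maps $\rho_1,\ldots,\rho_{rT}$, and let $\mathcal F$ consist of the injective ones. To bound the number of relevant graphs $R$ we use sample compression, as in \cite{FW}. If no $\rho_j$ is good for $(P,R)$, then this stays true after deleting the edges of $R$ that lie in no $\im(\rho_j)$. What remains has the form
$$R_I=\{\rho_j(\lambda)\rho_j(\lambda'):(j,\lambda,\lambda')\in I\}$$
for a set $I\subseteq[rT]\times\Lambda^2$ of size at most $T$.

There are at most $(er\ell^2)^T$ choices for $I$, and at most $2^{c\ell}\le2^T$ choices for $P$. Fix $I$ and $P$, and expose the maps whose indices occur in $I$. This determines the graph $R_I$ (ignore any loops). At least $rT/2$ maps are still unexposed, and the probability that none of them is good for $(P,R_I)$ is at most $e^{-\gamma rT/4}$. Finally,
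$$e^{\gamma r/4}\ge\gamma^2r^2/32>2er\ell^2.$$
So the probability that $\mathcal F$ fails is at most $(2er\ell^2e^{-\gamma r/4})^T<1$.
\end{proof}

We now define the two graphs. Fix $A,B$ as in Lemma \ref{lem-outer}. For $v\in\mathcal T$, let $\Lambda_v=[M]\times\Acc(v)$, and let $\mathcal F_v$ be the family given by Lemma \ref{lem-family} for $\Lambda_v$. The elements of the sets $\Lambda_v$ are called \emph{labels}.

\begin{definition}
Labels $(a,\alpha)\in\Lambda_v$ and $(a',\alpha')\in\Lambda_{v'}$ are \emph{$A$-close} if either $aa'\in E(A)$, or $a=a'$ and $\alpha,\alpha'$ agree on $D_v\cap D_{v'}$.
\end{definition}

In particular, two labels in the same set $\Lambda_v$ are $A$-close if and only if they are equal or their first coordinates are adjacent in $A$.

The vertices of $H$ are the triples $(b,v,\rho)$ with $b\in[M]$, $v\in\mathcal T$ and $\rho\in\mathcal F_v$. Vertices $(b,v,\rho)$ and $(b',v',\rho')$ are adjacent if and only if both of the following hold:
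\begin{itemize}
\item[(i)] $bb'\in E(B)$ or $(b,v)=(b',v')$;
\item[(ii)] $\rho(\lambda)\ne\rho'(\lambda')$ whenever $\lambda\in\Lambda_v$ and $\lambda'\in\Lambda_{v'}$ are $A$-close.
\end{itemize}
There are no loops, because each label is $A$-close to itself. The graph $G$ is defined in the same way with $A$ and $B$ interchanged, and we write its vertices as $(a,u,\pi)$. The order of each graph is at most
$$M|\mathcal T|\cdot200L\ell^52^{12L}c\le|\mathcal T|(Lm)^{61}2^{12L}c.$$

\begin{claim}\label{clm-product}
$\chi(G\times H)\le2c$.
\end{claim}
\begin{proof}
Define
$$\Phi((a,u,\pi),(b,v,\rho))=\begin{cases}\rho(a,z^u|_{D_v}),&\text{if $z^u$ passes $v$,}\\ c+\pi(b,z^v|_{D_u}),&\text{otherwise.}\end{cases}$$
The second value is defined by (T1). Consider adjacent vertices $((a,u,\pi),(b,v,\rho))$ and $((a',u',\pi'),(b',v',\rho'))$ of the product. If they fall under different cases, their colours differ. Suppose both fall under the first case. Condition (i) for $G$ says that $aa'\in E(A)$ or $(a,u)=(a',u')$. Either way, the labels $(a,z^u|_{D_v})$ and $(a',z^{u'}|_{D_{v'}})$ are $A$-close. So the colours differ by condition (ii) for $H$. The second case is symmetric.
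\end{proof}

By symmetry, it remains to show that $\chi(H)>Lc$. Suppose that $\Psi:V(H)\to[Lc]$ is a proper colouring. From now on, ``close'' means $A$-close. The next definition and the two claims after it adapt the large colour classes of Shitov \cite{Shitov} and the robust colours of He and Wigderson \cite{HW}.

\begin{definition}
Let $b\in[M]$, $v\in\mathcal T$, $\lambda\in\Lambda_v$ and $i\in[c]$. A colour $\kappa$ is \emph{rich} at $(b,v,\lambda,i)$ if for every $E\subseteq[c]-\{i\}$ with $|E|\le\ell$, there is $\rho\in\mathcal F_v$ with
$$\Psi(b,v,\rho)=\kappa,\qquad\rho(\lambda)=i,\qquad\im(\rho)\cap E=\emptyset.$$
\end{definition}

\begin{claim}\label{clm-close}
Assume $\kappa$ is rich at $(b,v,\lambda,i)$ and at $(b',v',\lambda',i')$, where $bb'\in E(B)$ or $(b,v)=(b',v')$. Then $i=i'$, and $\lambda,\lambda'$ are close.
\end{claim}
\begin{proof}
Choose $\rho$ for the first quadruple using $E=\{i'\}-\{i\}$. Then choose $\rho'$ for the second using $E=\im(\rho)-\{i'\}$. The two images can meet only in $i'$, and only if $i=i'$. The vertices $(b,v,\rho)$ and $(b',v',\rho')$ have the same colour and satisfy (i), so they violate (ii). Thus $\rho(\mu)=\rho'(\mu')$ for some close labels $\mu,\mu'$. This common value must be $i=i'$. As the maps are injective, $\mu=\lambda$ and $\mu'=\lambda'$.
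\end{proof}

\begin{claim}\label{clm-label}
For each pair $(b,v)$ there are a label $\lambda(b,v)\in\Lambda_v$ and a set $\mathcal C(b,v)$ of at least $c/2$ colours such that each $\kappa\in\mathcal C(b,v)$ is rich at $(b,v,\lambda(b,v),i)$ for some $i$.
\end{claim}
\begin{proof}
We fix $(b,v)$ and omit it from the notation. For $\lambda\in\Lambda_v$, let
$$P_\lambda=\{i\in[c]:\text{no colour is rich at }(\lambda,i)\}.$$
By Claim \ref{clm-close}, the pairs $(\lambda,i)$ at which a given colour is rich all have the same $i$. There are at most three of them, since $A$ is $K_4$-free. Hence $\sum_\lambda(c-|P_\lambda|)\le3Lc$. Also, if $|P_\lambda|\le c/2$ for some $\lambda$, then this label is as required. So suppose that $|P_\lambda|>c/2$ for all $\lambda$.

For each colour $\kappa$ used on $\mathcal F_v$, fix a map $\rho_\kappa$ of colour $\kappa$. Let $i\in\im(\rho_\kappa)$ and $\lambda\in\Lambda_v$ be such that $\kappa$ is not rich at $(\lambda,i)$. Then there is a set $E_{\kappa,\lambda,i}\subseteq[c]-\{i\}$ of size at most $\ell$ that meets the image of every map of colour $\kappa$ sending $\lambda$ to $i$. Join $i$ to every element of $E_{\kappa,\lambda,i}$. Doing this for all such $\kappa,i,\lambda$ gives a graph $R$ on $[c]$ with at most $Lc\ell^3$ edges.

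Let $\rho\in\mathcal F_v$ be given by Lemma \ref{lem-family}, and let $\kappa$ be its colour. Maps with disjoint images give adjacent vertices, so some value $i=\rho(\lambda)$ lies in $\im(\rho_\kappa)$. As $i\in P_\lambda$, the colour $\kappa$ is not rich at $(\lambda,i)$. So $\im(\rho)$ meets $E_{\kappa,\lambda,i}$, and therefore contains an edge of $R$. This contradicts the choice of $\rho$.
\end{proof}

Let $S(v,\kappa)=\{b\in[M]:\kappa\in\mathcal C(b,v)\}$. We say that $\kappa$ is \emph{popular} at $v$ if $|S(v,\kappa)|\ge M/(4L)$. In this case, Claim \ref{clm-close} shows that the map $b\mapsto\lambda(b,v)$ on $S(v,\kappa)$ satisfies the hypothesis of Lemma \ref{lem-outer}(b), once $\Acc(v)$ is identified with a subset of $[m]$. So this map is constant on a set $S'(v,\kappa)\subseteq S(v,\kappa)$ with
$$|S'(v,\kappa)|\ge|S(v,\kappa)|/6\ge M/(24L).$$
Denote the constant value by $\lambda_{v,\kappa}$.

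\begin{claim}\label{clm-many}
For each $v$, there are at least $c/24$ colours $\kappa$ that are popular at $v$ and have the same label $\lambda_{v,\kappa}$.
\end{claim}
\begin{proof}
By Claim \ref{clm-label}, $\sum_\kappa|S(v,\kappa)|\ge Mc/2$. The colours that are not popular contribute at most $Lc\cdot M/(4L)=Mc/4$. So the sizes of the sets $S'(v,\kappa)$ add up to at least $Mc/24$, and some $b$ lies in at least $c/24$ of these sets. The corresponding colours all have $\lambda_{v,\kappa}=\lambda(b,v)$.
\end{proof}

\begin{claim}\label{clm-three}
For each colour $\kappa$ there are assignments $z_{\kappa,1},z_{\kappa,2},z_{\kappa,3}$ such that, whenever $\kappa$ is popular at $v$ and $\lambda_{v,\kappa}=(a,\alpha)$, one of the three restricts to $\alpha$ on $D_v$.
\end{claim}
\begin{proof}
If $\kappa$ is popular at $v$ and at $v'$, then by Lemma \ref{lem-outer}(a) an edge of $B$ joins $S'(v,\kappa)$ to $S'(v',\kappa)$. By Claim \ref{clm-close}, the labels $\lambda_{v,\kappa}$ and $\lambda_{v',\kappa}$ are close. So, as $v$ varies, the first coordinates of the labels $\lambda_{v,\kappa}$ form a clique of $A$, and take at most three values. The answers that occur with a given first coordinate agree pairwise on their common variables, so they extend to a single assignment. If this produces fewer than three assignments, add arbitrary ones.
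\end{proof}

Let $z=z_{\kappa,j}$, where $(\kappa,j)$ is uniformly distributed in $[Lc]\times[3]$. By Claims \ref{clm-many} and \ref{clm-three}, every test $v$ has an accepted answer $\alpha$ with
$$\Pr[z|_{D_v}=\alpha]\ge\frac{c/24}{3Lc}=\frac1{72L}.$$
This contradicts (T2), and Theorem \ref{thm-reduction} is proved.

\section{Tests with few answers}\label{sec-few}

Theorem \ref{thm-reduction} requires $c$ to be at least a fixed power of $Lm$, so we want $m$ to be small.

\begin{theorem}\label{thm-system}
For each integer $k\ge1$ there is a $(k,m)$-system $\mathcal T$ with $m=O(k^{30})$ and $|\mathcal T|=2^{O(k)}$.
\end{theorem}

As in the first example, a test checks that $x-y$ is a square. But now it reads only a few linear combinations of the coordinates of $x$ and of a certificate. The tools are standard for probabilistically checkable proofs. They are linearity testing \cite{BLR} and its Fourier analysis \cite{BCHKS}, the encoding of a certificate as a linear function \cite{ALMSS}, and the checking of a polynomial divisibility at one random point \cite{GGPR}. We first prove the form of the linearity test that we need. Write $\ip x\xi=\sum_jx_j\xi_j$.

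\begin{lemma}\label{lem-linear}
Let $J\ge2$ be an integer, $\epsilon=2/J$, and $\F$ a field of order $q\ge J^2$. For a function $\phi:\F^\nu\to\F$, let $\mathcal L(\phi)$ be the set of $x\in\F^\nu$ such that $\phi(\xi)=\ip x\xi$ for at least $\epsilon q^\nu$ vectors $\xi$. Then $|\mathcal L(\phi)|<J$.

Moreover, let $W$ be a subspace of $\F^\nu$, and let $r,r'\in\F^\nu$ be independent and uniformly random. The probability that $\phi$ is linear on $W+\spn(r,r')$, but agrees on $W$ with no function $\ip x\cdot$ with $x\in\mathcal L(\phi)$, is at most $4\epsilon$.
\end{lemma}
\begin{proof}
Distinct linear functions agree on a fraction $1/q$ of $\F^\nu$. If $\mathcal L(\phi)$ had $J$ members, the sets where they agree with $\phi$ would cover a fraction at least $J\epsilon-J^2/(2q)>1$ of $\F^\nu$. So $|\mathcal L(\phi)|<J$.

Call $\xi$ \emph{unexplained} if $\phi(\xi)\ne\ip x\xi$ for all $x\in\mathcal L(\phi)$. We show that
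\begin{equation}\label{eq-linear}
\Pr[\phi\text{ is linear on }\spn(r,r')\text{ and $r$ is unexplained}]\le2\epsilon.
\end{equation}
Let $\Gamma\subseteq\F^{\nu+1}$ be the set of pairs $(\xi,\phi(\xi))$ for which $\phi$ is linear on $\spn(\xi)$. Let $\Gamma'\subseteq\Gamma$ consist of those with $\xi$ unexplained. Fix a non-trivial additive character $\psi$ of $\F$, and put $\widehat S(\omega)=\sum_{\zeta\in S}\psi(\ip\omega\zeta)$ for $S\subseteq\F^{\nu+1}$. The number of pairs $(r,r')$ counted in (\ref{eq-linear}) is at most
\begin{equation}\label{eq-fourier}
|\{(\zeta',\zeta)\in\Gamma'\times\Gamma:\zeta'+\zeta\in\Gamma\}|=q^{-\nu-1}\sum_{\omega\in\F^{\nu+1}}\widehat{\Gamma'}(\omega)\,|\widehat\Gamma(\omega)|^2.
\end{equation}
The set $\Gamma'$ is closed under multiplication by non-zero scalars. Averaging over these scalars gives
$$\widehat{\Gamma'}(\omega)=|\Gamma'\cap\omega^\perp|-\frac{|\Gamma'\setminus\omega^\perp|}{q-1}\le|\Gamma'\cap\omega^\perp|.$$
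If the last coordinate of $\omega$ is non-zero, then $\omega^\perp$ is the graph of a linear function $\ip x\cdot$. It misses $\Gamma'$ if $x\in\mathcal L(\phi)$, and otherwise meets $\Gamma'$ in fewer than $\epsilon q^\nu$ points. By Parseval's identity, $\sum_\omega|\widehat\Gamma(\omega)|^2=q^{\nu+1}|\Gamma|\le q^{2\nu+1}$. So these $\omega$ contribute at most $\epsilon q^{2\nu}$ to (\ref{eq-fourier}). For the $\omega$ with last coordinate zero, we have $\widehat{\Gamma'}(\omega)\le q^\nu$, and Parseval's identity on $\F^\nu$ shows that the numbers $|\widehat\Gamma(\omega)|^2$ add up to $q^\nu|\Gamma|\le q^{2\nu}$. So these $\omega$ contribute at most $q^{2\nu-1}\le\epsilon q^{2\nu}$. This proves (\ref{eq-linear}).

Now assume $(r,r')$ belongs to the event in the lemma. For each $x\in\mathcal L(\phi)$, the function $w\mapsto\phi(r+w)-\ip x{r+w}$ is affine and non-constant on $W$, so it vanishes on a fraction $1/q$ of $W$. As $J/q\le1/2$, the vector $r+w$ is unexplained for at least half of the $w\in W$. Also $\phi$ is linear on $\spn(r+w,r')$ for every $w\in W$. When $r,r'\in\F^\nu$ and $w\in W$ are independent and uniform, the pair $(r+w,r')$ is uniform. So by (\ref{eq-linear}), the event in the lemma has probability at most $4\epsilon$.
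\end{proof}

We turn to the proof of Theorem \ref{thm-system}. Let $J=200k$ and $\epsilon=2/J=1/(100k)$. Let $q$ be the least odd power of $3$ with $q\ge J^3$, and let $d$ be the least odd positive integer with $Q=q^d\ge64^{2k}$. Then
$$q\le9J^3,\qquad d\le2k,\qquad Q\le q^264^{2k},\qquad Q\equiv3\pmod4.$$
Let $\F=\F_q$, and let $g\in\F[t]$ be irreducible of degree $d$. Identify $\F^d$ with the set of polynomials of degree less than $d$, and with the field $\F_Q=\F[t]/(g)$. Then $x-y$ is a square in $\F_Q$ if and only if there are $w,h\in\F^d$ with
\begin{equation}\label{eq-square}
w^2-x+y-gh=0\quad\text{in }\F[t].
\end{equation}

An assignment $z$ consists of a function $z_*:\F^d\to\F$ and a function $z_y:\F^{3d}\to\F$ for each $y\in\F^d$. There is one test for each choice of the parameters
$$y,s,s',r,r'\in\F^d,\qquad\bar r,\bar r'\in\F^{3d},\qquad\tau\in\F.$$
We call $y$ the \emph{type} of the test. Let $e_\tau=(1,\tau,\ldots,\tau^{d-1})$, so that $\ip x{e_\tau}=x(\tau)$. In $\F^{3d}$, put
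$$e_0=(s',0,0),\quad e_1=(e_\tau,0,0),\quad e_2=(0,e_\tau,0),\quad e_3=(0,0,e_\tau).$$
Let $W=\spn(s,s')$ and $\bar W=\spn(e_0,e_1,e_2,e_3)$. The test reads $z_*$ on $W+\spn(r,r')$, and reads $z_y$ on $\bar W+\spn(\bar r,\bar r')$. It accepts if both restrictions are linear and
\begin{equation}\label{eq-test}
z_*(s')=z_y(e_0),\qquad z_y(e_2)^2-z_y(e_1)+y(\tau)-g(\tau)z_y(e_3)=0.
\end{equation}
There are $qQ^{11}=2^{O(k)}$ tests. The two subspaces have dimensions at most $4$ and $6$, so each test has at most $m=q^{10}=O(k^{30})$ accepted answers.

For a test $u$ of type $x$, define $z^u$ as follows. Let $z^u_*=\ip x\cdot$. If $x-y$ is a square, let $z^u_y=\ip{(x,w,h)}\cdot$, where $w,h$ satisfy (\ref{eq-square}). Otherwise let $z^u_y=0$. Then $z^u$ passes all tests of type $y$ whenever $x-y$ is a square. One of $x-y$ and $y-x$ is a square, so (T1) holds. The following claim finishes the proof of Theorem \ref{thm-system}.

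\begin{claim}
These tests satisfy {\rm(T2)}.
\end{claim}
\begin{proof}
Let $z$ be a random assignment with any distribution. We choose first $s$, then $y$, and then the other parameters.

Say that $s$ \emph{separates} $z$ if the values $\ip xs$, for $x\in\mathcal L(z_*)$, are distinct. For fixed $z$, a random $s$ fails to separate $z$ with probability at most $J^2/(2q)\le\epsilon$. So we can fix $s$ such that $\Pr_z[s\text{ does not separate }z]\le\epsilon$.

If $s$ separates $z$ and some $x\in\mathcal L(z_*)$ has $\ip xs=z_*(s)$, denote this unique $x$ by $x(z)$. Otherwise $x(z)$ is undefined. Let $p_x=\Pr_z[x(z)=x]$, and call $x$ \emph{heavy} if $p_x\ge1/(2k)$. There are at most $2k$ heavy elements. By Lemma \ref{lem-paley}, we can fix $y$ such that $x-y$ is a non-square for every heavy $x$.

Choose the remaining parameters independently and uniformly at random. Call $z$ \emph{bad} if at least one of the following holds.
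\begin{itemize}
\item[(B1)] $s$ does not separate $z$.
\item[(B2)] $z_*$ is linear on $W+\spn(r,r')$, but no member of $\mathcal L(z_*)$ agrees with it on $W$.
\item[(B3)] $z_y$ is linear on $\bar W+\spn(\bar r,\bar r')$, but no member of $\mathcal L(z_y)$ agrees with it on $\bar W$.
\item[(B4)] $x(z)$ is defined, and some $(x',w,h)\in\mathcal L(z_y)$ has $x'\ne x(z)$ and $\ip{x'}{s'}=\ip{x(z)}{s'}$.
\item[(B5)] For some $(x',w,h)\in\mathcal L(z_y)$, the polynomial $w^2-x'+y-gh$ is non-zero and vanishes at $\tau$.
\end{itemize}
For fixed $z$, each of (B2) and (B3) has probability at most $4\epsilon$. This follows from Lemma \ref{lem-linear} after conditioning on $s'$ and $\tau$. The probability of (B4) is at most $J/q\le\epsilon$, and that of (B5) is at most $2dJ/q\le\epsilon$. Hence $\beta=\Pr_z[z\text{ is bad}]$ has expectation at most $11\epsilon$.

Let $\Delta$ be the sum of $p_xp_{x'}$ over all ordered pairs $x\ne x'$ with $\ip x{s'}=\ip{x'}{s'}$. Its expectation is at most $1/q$. So the expectation of $4k\beta+16k^2\Delta$ is at most $0.44+16k^2/q<1$. We can therefore fix the remaining parameters so that
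$$\beta<\frac1{4k},\qquad\Delta<\frac1{16k^2}.$$
Let $v$ be the resulting test. Let $\alpha\in\Acc(v)$, and let $\theta$ be the value that $\alpha$ prescribes for $z_*(s')$.

Assume $z|_{D_v}=\alpha$ and $z$ is not bad. As (B1) and (B2) fail, $x(z)$ is defined and $\ip{x(z)}{s'}=\theta$. As (B3) fails, some $(x',w,h)\in\mathcal L(z_y)$ agrees with $z_y$ on $\bar W$. The first equation in (\ref{eq-test}) gives $\ip{x'}{s'}=\theta$, so $x'=x(z)$ because (B4) fails. The second equation says that $w^2-x'+y-gh$ vanishes at $\tau$, so this polynomial is zero because (B5) fails. Thus $x(z)-y$ is a square, and $x(z)$ is not heavy.

It follows that $\Pr[z|_{D_v}=\alpha]\le\beta+\sigma$, where $\sigma$ is the sum of $p_x$ over the non-heavy $x$ with $\ip x{s'}=\theta$. Expanding the square gives $\sigma^2\le\sigma/(2k)+\Delta$. If $\sigma\ge3/(4k)$, this would imply $\Delta\ge3/(16k^2)$. So $\sigma<3/(4k)$, and $\beta+\sigma<1/k$.
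\end{proof}

\section{The Poljak-R\"odl function}

We now combine the two preceding sections.

\begin{theorem}\label{thm-main}
There is an absolute constant $C\ge1$ with the following property. For all integers $L\ge2$ and $c\ge L^C$, there are graphs $G,H$, each with at most $2^{CL}c$ vertices, such that
$$\chi(G\times H)\le c\qquad\text{and}\qquad\chi(G),\chi(H)>Lc.$$
Consequently, with $\delta=1/(C+1)$,
$$f(n,N)\le\frac{4Cn}{\log(2N/n)}\qquad\text{for all }n\le N\le n2^{n^\delta}.$$
\end{theorem}
\begin{proof}
Let $L'=\max\{3L,\lceil L_0\rceil\}$ and $c'=\lfloor c/2\rfloor\ge c/3$. As $L\ge2$, Theorem \ref{thm-system} gives a $(72L',m)$-system $\mathcal T$ with $m\le L^{O(1)}$ and $|\mathcal T|\le2^{O(L)}$. If $C$ is large enough, then $c'\ge(L'm)^{52}$ and $|\mathcal T|(L'm)^{61}2^{12L'}\le2^{CL}$. Apply Theorem \ref{thm-reduction} with $L'$ and $c'$. The resulting graphs have the required order, $\chi(G\times H)\le2c'\le c$, and $\chi(G),\chi(H)>L'c'\ge Lc$.

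For the second statement, let $L=\lfloor C^{-1}\log(N/n)\rfloor$. If $L<2$, then $\log(2N/n)<2C+1\le4C$, and it suffices to take $G=H=K_n$. Assume $L\ge2$, and let $c=\lceil n/L\rceil$. Since $L\le n^\delta$, we have $c\ge n/L\ge L^C$. The first statement gives graphs with at most $2^{CL}n\le N$ vertices and with chromatic number greater than $Lc\ge n$. Hence $f(n,N)\le c\le2n/L$. The bound follows, as $\log(2N/n)<C(L+1)+1\le2CL$.
\end{proof}

In particular, for each $0<\epsilon<1$ and all sufficiently large $n$, there are two graphs of chromatic number at least $n$, with at most $2^{4C/\epsilon}n$ vertices each, whose product has chromatic number at most $\epsilon n$.

\section{Lower bound for $f(n,N)$}

The matching lower bound is not essentially new. Up to the constant, it follows by greedy colouring from Tardif's inequality $\chi(G\times H)\ge\frac12\min\{\chi_f(G),\chi_f(H)\}$ \cite{Tardif-frac}, or from \cite{Zhu-frac}. For completeness we give a direct proof, which splits the colour classes in the way that independent sets are split in \cite{Zhu-frac}.

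\begin{theorem}\label{thm-lower}
For all $N\ge n\ge1$, we have $\displaystyle f(n,N)\ge\frac{n}{4\log(2N/n)}$.
\end{theorem}
\begin{proof}
Let $G,H$ have at most $N$ vertices and chromatic number at least $n$. Let $\Phi$ be a proper $c$-colouring of $G\times H$. Call $(x,y)$ a \emph{$G$-pair} if no neighbour $x'$ of $x$ has $\Phi(x',y)=\Phi(x,y)$. Call it an \emph{$H$-pair} if no neighbour $y'$ of $y$ has $\Phi(x,y')=\Phi(x,y)$. Every pair is of at least one kind, since otherwise two adjacent vertices $(x',y)$ and $(x,y')$ would have the same colour. For fixed $y$, the vertices $x$ for which $(x,y)$ is a $G$-pair induce a $c$-colourable subgraph of $G$. The symmetric statement holds for $H$.

Start with $X=V(G)$ and $Y=V(H)$, and repeat the following step while both sets have more than $n/2$ elements. If at least half of the pairs in $X\times Y$ are $G$-pairs, then $X$ has a $c$-colourable subset of size at least $|X|/2$, and we delete it from $X$. Otherwise at least half of the pairs are $H$-pairs, and we delete such a subset from $Y$.

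By symmetry, assume the process ends with $|X|\le n/2$, after $j\ge1$ deletions from $X$. Just before the last of these deletions, $n/2<|X|\le N/2^{j-1}$. So $j<1+\log(2N/n)\le2\log(2N/n)$. The theorem now follows from $n\le\chi(G)\le jc+n/2$.
\end{proof}

\begin{corollary}\label{cor}
Uniformly for $n\le N\le n2^{n^\delta}$, we have $f(n,N)=\Theta(n/\log(2N/n))$. Moreover, as $N\to\infty$,
$$\max_{|V(G)|,|V(H)|\le N}\ \frac{\min\{\chi(G),\chi(H)\}}{\chi(G\times H)}=\Theta(\log N),$$
and a ratio of this order is attained by graphs with $\chi(G\times H)=O((\log N)^C)$.
\end{corollary}
\begin{proof}
The first statement combines Theorems \ref{thm-main} and \ref{thm-lower}. By Theorem \ref{thm-lower}, the ratio is at most $4\log(2N)$. For the remaining assertions, apply Theorem \ref{thm-main} with $n=\lceil(\log N)^{C+1}\rceil$.
\end{proof}

Our maps are injective on the set of labels, so the construction needs $c$ to be at least a power of $L$. This is the reason for the restriction $N\le n2^{n^\delta}$. Theorem \ref{thm-lower} shows that factors of chromatic number $n$ whose product has bounded chromatic number need $N\ge2^{\Omega(n)}$. We have not been able to decide whether $N=2^{O(n)}$ suffices.

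\begin{question}\label{question}
Is $f(n,N)=\Theta\left(1+\dfrac{n}{\log(2N/n)}\right)$ for all $N\ge n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy, Proof verification and the hardness of approximation problems, J. ACM 45 (1998), 501--555.

\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H\aa stad, M. Kiwi and M. Sudan, Linearity testing in characteristic two, IEEE Trans. Inform. Theory 42 (1996), 1781--1795.

\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld, Self-testing/correcting with applications to numerical problems, J. Comput. System Sci. 47 (1993), 549--595.

\bibitem{ES} M. El-Zahar and N. Sauer, The chromatic number of the product of two 4-chromatic graphs is 4, Combinatorica 5 (1985), 121--126.

\bibitem{FGLSS} U. Feige, S. Goldwasser, L. Lov\'asz, S. Safra and M. Szegedy, Interactive proofs and the hardness of approximating cliques, J. ACM 43 (1996), 268--292.

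\bibitem{FK} U. Feige and J. Kilian, Zero knowledge and the chromatic number, J. Comput. System Sci. 57 (1998), 187--199.

\bibitem{FW} S. Floyd and M. Warmuth, Sample compression, learnability, and the Vapnik-Chervonenkis dimension, Machine Learning 21 (1995), 269--304.

\bibitem{GGPR} R. Gennaro, C. Gentry, B. Parno and M. Raykova, Quadratic span programs and succinct NIZKs without PCPs, EUROCRYPT 2013, 626--645.

\bibitem{GS} R. L. Graham and J. H. Spencer, A constructive solution to a tournament problem, Canad. Math. Bull. 14 (1971), 45--48.

\bibitem{HW} X. He and Y. Wigderson, Hedetniemi's conjecture is asymptotically false, J. Combin. Theory Ser. B 146 (2021), 485--494.

\bibitem{Hedetniemi} S. Hedetniemi, Homomorphisms of graphs and automata, Technical Report 03105-44-T, University of Michigan, 1966.

\bibitem{LN} R. Lidl and H. Niederreiter, Finite Fields, 2nd edition, Cambridge University Press, 1997.

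\bibitem{PR} S. Poljak and V. R\"odl, On the arc-chromatic number of a digraph, J. Combin. Theory Ser. B 31 (1981), 190--198.

\bibitem{Raanes} S. Raanes, Counterexamples to the weak Hedetniemi conjecture, arXiv:2608.07818.

\bibitem{Shitov} Y. Shitov, Counterexamples to Hedetniemi's conjecture, Ann. of Math. 190 (2019), 663--667.

\bibitem{Tardif-frac} C. Tardif, The chromatic number of the product of two graphs is at least half the minimum of the fractional chromatic numbers of the factors, Comment. Math. Univ. Carolin. 42 (2001), 353--355.

\bibitem{Tardif5} C. Tardif, The chromatic number of the product of 5-chromatic graphs can be 4, Combinatorica 43 (2023), 1067--1073.

\bibitem{TZ} C. Tardif and X. Zhu, A note on Hedetniemi's conjecture, Stahl's conjecture and the Poljak-R\"odl function, Electron. J. Combin. 26(4) (2019), P4.32.

\bibitem{Wrochna} M. Wrochna, Smaller counterexamples to Hedetniemi's conjecture, arXiv:2012.13558.

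\bibitem{Zeiss} J. A. Zeiss, Hedetniemi's conjecture for Shannon OR-capacity: counterexamples and asymptotic separation, arXiv:2610.41977.

\bibitem{Zhu-frac} X. Zhu, The fractional version of Hedetniemi's conjecture is true, European J. Combin. 32 (2011), 1168--1175.

\bibitem{Zhu} X. Zhu, On Hedetniemi's conjecture and the Poljak-R\"odl function, arXiv:1911.12015. See also: A note on the Poljak-R\"odl function, Electron. J. Combin. 27(3) (2020), P3.2.

\bibitem{Zhu-small} X. Zhu, Relatively small counterexamples to Hedetniemi's conjecture, arXiv:2004.09028.

\end{thebibliography}

\end{document}
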